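# Homological mirror symmetry for Gross fibrations and for hypersurfaces in algebraic tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a semi-projective toric Calabi–Yau manifold of any dimension, with any toric Kähler class, and let $M$ be the complement of a smooth anticanonical divisor $\{w=1\}$. We prove that the non-exact wrapped Fukaya category of $M$ is derived equivalent to coherent sheaves on the Hori–Vafa mirror, whose coefficients are given by the hypergeometric mirror map. We deduce homological mirror symmetry, including generation, for the Landau–Ginzburg model $(X,w)$ and its mirror hypersurface.

## 1. Introduction

### 1.1 Results

Let $P\subset\mathbb R^d$ be a $d$-dimensional lattice polytope, $d\ge1$, with set of lattice points $P_{\mathbb Z}$. Put $n=d+1$. Let $\lambda:P_{\mathbb Z}\to\mathbb R$ induce, by its lower convex hull, a unimodular triangulation of $P$. The polyhedron
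$$\Delta=\{(\mu,\eta)\in\mathbb R^d\times\mathbb R:\ \ell_\alpha:=\eta-\langle\alpha,\mu\rangle+\lambda_\alpha\ge0\ \text{ for all }\alpha\in P_{\mathbb Z}\}$$
defines a toric Calabi–Yau $n$-fold $X$ with a Kähler class. Let $w:X\to\mathbb C$ be the monomial vanishing simply on every toric divisor. Let $M=X\setminus w^{-1}(1)$, with the completed symplectic form of §2.

Let $\Lambda$ be the Novikov field over $\mathbb C$ in the variable $t$. It is algebraically closed. Put
$$F_\alpha(z)=\sum_k\frac{(-1)^{k_\alpha}(-k_\alpha-1)!}{\prod_{\beta\ne\alpha}k_\beta!}\,z^k,$$
summed over $k\in\mathbb Z^{P_{\mathbb Z}}$ with $\sum k_\beta(\beta,1)=0$, $k_\alpha<0$, and $k_\beta\ge0$ for $\beta\neq\alpha$. The inverse mirror map is the unique solution of $z_\alpha=t^{\lambda_\alpha}\exp F_\alpha(z)$ with leading terms $t^{\lambda_\alpha}$. Set
$$A=\Lambda[u_1^{\pm1},\dots,u_d^{\pm1}],\qquad g=\sum_\alpha z_\alpha u^\alpha\in A.$$
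For $X=K_{\mathbb P^2}$, with $Q=t^{\omega(\mathrm{line})}$, this gives $g=u_1+u_2+Q/u_1u_2+1-2Q+5Q^2-32Q^3+\cdots$.

In §3 we construct the wrapped $A_\infty$-category $\mathcal W(M)$, using Groman's Lipschitz wrapping.

**Theorem A.** *A Lagrangian section $L$ of the Gross fibration split-generates $\mathcal W(M)$. There is an equivalence*
$$D^\pi\mathcal W(M)\simeq D^b\mathrm{Coh}\big(\operatorname{Spec}A[x,y]/(xy-g)\big)$$
*taking $L$ to the structure sheaf.*

Placing a stop over the ray $[1,\infty)$ gives the fibrewise wrapped category $\mathcal W(X,w)$ (§7).

**Theorem B.** *The Lagrangian $U$ fibred over a U-shaped arc around $0$ split-generates $\mathcal W(X,w)$, and*
$$D^\pi\mathcal W(X,w)\simeq D^b\mathrm{Coh}\big(\operatorname{Spec}A/(g)\big).$$

**Corollary C.** *Every closed connected brane in $M$ with a rank one local system is mirror to a shifted skyscraper sheaf. In particular, it has the rational cohomology ring of $T^n$.*

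### 1.2 Previous work

For $n\le3$, Groman [Gr] constructed the cohomological wrapped category of $M$. He showed that $HW^*(L,L)$ has the form above, determining $g$ to leading order. He announced an $A_\infty$ refinement, homological mirror symmetry, and a calculation of the mirror map. To my knowledge these have not appeared.

The exact case $X=\mathbb C^n$ of Theorem A is due to Abouzaid–Sylvan [ASy] and Gammage [Gam]; see also [Pa]. For non-exact results on surfaces see [HK, Gr2].

Abouzaid and Auroux [AA] embedded $D^b\mathrm{Coh}$ of the hypersurface into a fibrewise wrapped category of $(X,w)$, for a suitable bulk class. They left generation open.

The SYZ mirror of $M$ was constructed in [CLL, AAK], and its coefficients were computed in [CCLT]. The papers [CPU, GS, FSZ] concern the opposite direction of mirror symmetry, in which the A-model is exact.

The new results are generation in both theorems, the construction and computation of $\mathcal W(M)$ in all dimensions, and the exact equation of the categorical mirror. I know of no earlier non-exact case of either equivalence with $n\geq3$.

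### 1.3 Method and scope

Generation by cocores is unavailable, because $M$ is not exact. Automatic generation [PS, Gan] assumes properness, although it suggested our argument. We use torus fibres to show that the open–closed image of the mirror volume form is a nowhere vanishing function. Seidel elements and an index calculation then show that it is a unit in symplectic cohomology.

As in [Gr, AA], objects are embedded, tautologically unobstructed Lagrangians. Our $\mathcal W(X,w)$ controls infinity by bounded geometry, whereas [AA] uses monomial admissibility. I do not construct a comparison between these two models.

We use the classical transversality, gluing and orientation theory of [HS, Se, Ab]. Virtual counts enter only through the following result.

**Open mirror theorem** ([CCLT], in the form of [Lau, §§4–5]). *For a toric fibre in $X$, stable discs of Maslov index two have classes $\beta_\alpha+k$. Here $k$ is an effective curve class, and $\beta_\alpha$ has boundary $(-\alpha,1)$ and area $\ell_\alpha$. Their counts through a point satisfy*
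$$\sum_kn_{\beta_\alpha+k}\,t^{\omega(k)}=t^{-\lambda_\alpha}z_\alpha.$$

## 2. The symplectic manifold

A tensor is called *bounded* if all its derivatives of order $\ge0$ are bounded.

### 2.1 A model with bounded geometry

Let $\mathbb T=\mathbb R^d/\mathbb Z^d$, and let $(\theta,\psi)\in\mathbb T\times\mathbb R/\mathbb Z$ be the angles conjugate to $(\mu,\eta)$. Put
$$\varphi(\mu)=\log\sum_\alpha e^{\langle\alpha,\mu\rangle-\lambda_\alpha},\qquad s=\eta-\varphi(\mu).$$
The Hessian of $\varphi$ is positive definite, and $\nabla\varphi$ is a bounded diffeomorphism onto $\operatorname{int}P$. Moreover $\min\ell_\alpha-\log|P_{\mathbb Z}|\le s<\min\ell_\alpha$.

Choose $\epsilon\in(0,1)$ so small that, at each point of $\Delta$, the facets with $\ell_\alpha<2\epsilon$ have nonempty intersection. Choose a convex function $\varrho$ on $[0,\infty)$ which vanishes for $\ell\ge\epsilon$, with $\varrho(\ell)-\ell\log\ell/4\pi$ smooth. On $\{s<5\}$ consider the symplectic potential
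$$\mathcal G=\sum_\alpha\varrho(\ell_\alpha)+\tfrac12s^2+\tfrac C2|\mu|^2 .$$
The Hessian of $s^2/2$ is $ds^2-s\operatorname{Hess}\varphi$. So $\operatorname{Hess}\mathcal G$ is uniformly positive for large $C$. It defines a toric Kähler structure [Abr], with holomorphic coordinates
$$e^{2\pi(\partial_\mu\mathcal G+i\theta)},\qquad w=\mathrm{const}\cdot e^{2\pi(\partial_\eta\mathcal G+i\psi)}.$$

We have $\partial_\eta\mathcal G=s+\sum\varrho'(\ell_\alpha)$, which equals $s$ when $s\ge1$. Where $\partial_\eta\mathcal G$ is bounded below, $\partial_\mu\mathcal G-C\mu$ is bounded. Thus $\nabla\mathcal G$ is a proper local diffeomorphism onto $\mathbb R^d\times(-\infty,5)$. This identifies $\{s<5\}$ with a sublevel set of $|w|$ in the toric variety. Normalize $w$ so that $\{s\le4\}=\{|w|\le1/10\}$.

On the cylinder $B=\mathbb C\setminus\{1\}$ write $w-1=e^{2\pi(p+iq)}$. The disc $|w|\le1/10$ lies in the box
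$$\square=\{|p|<1,\ |q-\tfrac12|<\tfrac14\}.$$
Let $D\subset B$ be the disc corresponding to $s\le2$. Let $B^\circ$ be the complement of the disc corresponding to $s\le1$.

Choose an area form $\sigma$ on $B^\circ$ which equals $ds\wedge d\psi$ for $s\le4$ and $dp\wedge dq$ outside $\square$. Define $M$ by gluing $\{s<4\}\subset X$ to $\mathbb R^d\times\mathbb T\times B^\circ$, where
$$\omega=d\mu\wedge(d\theta+\nabla\varphi\,d\psi)+\sigma,\qquad\psi=\arg w/2\pi .$$
The two forms agree on the overlap. Over a simply connected part of $B^\circ$, a real branch $\tilde\psi$ gives *product coordinates*
$$\theta'=\theta+\tilde\psi\,\nabla\varphi,\qquad\omega=d\mu\wedge d\theta'+\sigma. \tag{1}$$

The manifold $M$ is equivariantly diffeomorphic to $X\setminus w^{-1}(1)$, and $(\mu,p):M\to\mathbb R^n$ is the Gross fibration. Its affine base is complete. For $n\le3$, Groman shows that such a completion is unique up to equivariant symplectomorphism [Gr, §3].

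Extend the toric complex structure to a compatible $J_M$ for which $w$ is holomorphic. To do so, interpolate its vertical part to the standard structure on $\mathbb R^d\times\mathbb T$.

*The resulting metric has bounded geometry.* Over $B^\circ$ this follows from the formula for $\omega$. At a point with $s\le4$, let $I=\{\alpha:\ell_\alpha<2\epsilon\}$ and use a toric Darboux chart $\mathbb C^I\times T^*T^{n-|I|}$. On a ball of uniform size, $\mathcal G-\sum_I\ell_\alpha\log\ell_\alpha/4\pi$ has bounded Hessian, and
$$\operatorname{Hess}\mathcal G\ge c\Big(d\mu^2+d\eta^2+\sum_Id\ell_\alpha^2/\ell_\alpha\Big).$$
After multiplication by constants, the holomorphic coordinates are therefore bounded on this ball, with Jacobian bounded below. The claim follows. The forms $d\mu,dp,dq$ are bounded too.

We grade $M$ by the complex volume form whose contraction with $\partial_{\theta_1},\dots,\partial_{\theta_d}$ is $d(p+iq)$. Near $w=0$ it is a constant times the toric volume form divided by $w-1$. Regular Gross fibres have constant phase.

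### 2.2 Lagrangians and wrapping

Let $\gamma\subset B\setminus\{|w|\le1/10\}$ be a properly embedded line whose ends are rays $q=\mathrm{const}\in\mathbb Q$. By (1),
$$L_\gamma=\{w\in\gamma,\ \theta=-\tilde\psi\,\nabla\varphi(\mu)\}$$
is Lagrangian. We use three kinds of Lagrangians:

- $L=L_\gamma$, for $\gamma=\{q=0\}$ and $\tilde\psi=0$;
- $U=L_\gamma$, where $\gamma\subset\{p\ge-1,\ 0<q<1\}$ comes from $p=+\infty$, goes round $D$, and returns;
- the Gross fibres $T_\nu=\{\mu=\nu,\ p=2\}$, with the translation-invariant spin structure.

Choose $a\in(0,1)$ and $b\in\operatorname{int}P$ with $1,a,b_1,\dots,b_d$ linearly independent over $\mathbb Q$. Let $\kappa(p)$ vanish on $[-1,1]$, with $\kappa''>0$ elsewhere, $\kappa'$ bounded, and $\kappa'\to\pm a$ at $\pm\infty$. Put
$$h=\varphi-\langle b,\mu\rangle+\mathrm{const}\ge0,\qquad H=h(\mu)+\kappa(p).$$
Then $dH$ is bounded and $H$ grows linearly. Its multiples are thus cofinal among Lipschitz Hamiltonians.

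Write $\Psi_G$ for the time-one flow of $G$, with the convention $X_G=J\nabla G$. For $G=kh(\mu)+f(w)$, the flow preserves $\mu$, and over $B^\circ$ it satisfies
$$\dot\theta+\dot\psi\,\nabla\varphi=k\nabla h. \tag{2}$$

Say that $G$ *separates* $(K,K')$ if $\operatorname{dist}(\Psi_Gz,K')$ has a positive lower bound for $z\in K$ outside a compact set. Say that it *separates the diagonal* if the same holds for $\operatorname{dist}(\Psi_Gz,z)$, $z\in M$. These are Groman's admissibility conditions.

**Lemma 1.** *Let $G=kH+f(w)$, where $k\ge1$ and $f$ is compactly supported and zero for $|w|\le1/10$. Then $G$ separates the diagonal and every pair $(L_\gamma,L_{\gamma'})$.*

*Proof.* Suppose the distance tends to zero along a sequence $z_j\to\infty$. If $|p(z_j)|\to\infty$, the flow shifts $q$ by an amount tending to $\pm ka\notin\mathbb Q$, a contradiction.

So assume that $p(z_j)$ is bounded, $|\mu_j|\to\infty$, and $\mu_j/|\mu_j|\to\mu_\infty$. Choose a facet $\{\langle e,\cdot\rangle=c\}$ of $P$, with $e,c$ integral, containing the face on which $\mu_\infty$ is maximal. Then $\langle e,\nabla\varphi(\mu_j)\rangle\to c$, and $\ell_\alpha\to\infty$ for $\alpha$ outside this facet.

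The angle $\Theta=\langle e,\theta\rangle+c\psi$ is invariant under the circles $(-\alpha,1)$ with $\alpha$ in the facet. It is therefore defined and uniformly Lipschitz near the trajectories of the $z_j$. By (2), or by the torus action where $|w|\le1/10$, the flow changes $\Theta$ by an amount tending to $k(c-\langle e,b\rangle)\notin\mathbb Z$. On $L_\gamma$ and $L_{\gamma'}$ we have $\Theta=\tilde\psi\,(c-\langle e,\nabla\varphi\rangle)\to0$. In both cases this is a contradiction. ∎

## 3. Floer theory

### 3.1 Branes

All almost complex structures are bounded and compatible. Let $\mathcal J_\partial$ be the contractible set of those for which the fibres of $w$ over $\partial D$ are complex.

A *brane* is a properly embedded, graded, spin Lagrangian $K$ with bounded second fundamental form and a uniform tubular neighbourhood. It carries a finite rank local system defined over the valuation ring of $\Lambda$. It also carries a set $\mathcal J_K$, which is either $\mathcal J_\partial$ or a single almost complex structure. For $J\in\mathcal J_K$ we require that no nonconstant $J$-disc has boundary on $K$, and no nonconstant $J$-sphere meets $K$.

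Fix any set $\mathcal L$ of branes containing $L$, such that $kH$ separates every pair for all $k\ge1$. The theorems hold for every such $\mathcal L$; in Theorem B we also assume $U\in\mathcal L$. Separation is automatic when one brane is compact, so we include all compact branes.

**Lemma 2.** *Let $u$ solve a Floer equation whose almost complex structures lie in $\mathcal J_\partial$ and whose Hamiltonian vector fields are tangent to the fibres over $\partial D$. Suppose its boundary and asymptotics lie over $B\setminus D$, and $w\circ u$ has degree zero over $D$. If $u$ has a point over $B\setminus D$, then it avoids $w^{-1}(D)$.*

*Proof.* Let $\Sigma$ be the domain. For $\zeta\in\partial D$, the hypersurface $\Sigma\times w^{-1}(\zeta)$ is complex for the structure making the graph of $u$ holomorphic. It has intersection number zero with the graph, so the two are disjoint. Now use connectedness. ∎

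The space $M\setminus w^{-1}(D)$ is aspherical, and $L_\gamma$ and $T_\nu$ are $\pi_1$-injective in it. Discs on them, and spheres, have degree zero over $D$. So they are branes with $\mathcal J_K=\mathcal J_\partial$.

### 3.2 Data, compactness and transversality

A *Floer datum of weight $k$* consists of $J_t$ and a nondegenerate separating Hamiltonian $kH+f_t$, with $f_t$ bounded. Here $k\ge1$, except that any integer is allowed for a pair with a compact member. There are finitely many chords or orbits.

On a punctured surface $\Sigma$ we use structures $J_z$ and a Hamiltonian one-form
$$\mathsf K=H\otimes\beta+f,\qquad d\beta\le0,\quad f\text{ bounded}.$$
On a boundary component labelled $K$, we require $J_z\in\mathcal J_K$ and $\mathsf K(\xi)|_K=0$ for $\xi$ tangent to the boundary. On ends and long necks, the data are Floer data. For given weights the space of choices is contractible when nonempty. So consistent choices over moduli of surfaces exist by the usual induction [Se, §9].

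Solutions are counted with weight $t^{\int u^*\omega}$ times holonomy. The curvature of $\mathsf K$ is $H\,d\beta\le0$ plus a bounded term supported in the thick part. Hence the geometric energy satisfies $E(u)\le\int u^*\omega+\mathrm{const}$.

The next lemma is a version of the estimate in [Gr, Appendix B].

**Lemma 3.** *In each compactified family of surfaces and data, solutions with $E(u)\le E$ lie in a fixed compact set.*

*Proof.* Give the domains metrics of uniformly bounded geometry, standard on ends and necks. The graph of $u$ is holomorphic for an almost complex structure on $\Sigma\times M$. This structure is bounded in the product metric, since it involves $X_H$ and not $H$ itself.

On balls of a uniform small radius, it is tamed by a constant form for which the boundary condition is Lagrangian. Monotonicity [Si] gives a uniform lower bound for the area of the graph in such a ball centred on it. The graph over a unit ball of $\Sigma$ has area at most $C(1+E)$. So the image of the concentric half-size ball has diameter at most $C'(1+E)$.

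Next, separation gives a compact set $Z$ and $\delta>0$ with the following property. Every path $c$ outside $Z$ with the relevant boundary conditions satisfies $\int|\dot c-X|^2\ge\delta$. Indeed, if $\Psi^\tau$ is the flow, then $(\Psi^\tau)^{-1}c(\tau)$ has speed at most $C|\dot c-X|$.

Thus $u$ meets $Z$ on each strip or cylinder of length greater than $E/\delta$. Every point of $\Sigma$ is within a uniformly bounded distance of such a region. The diameter estimate finishes the proof. ∎

Boundary bubbling is excluded by the definition of a brane. Since $c_1=0$, simple spheres generically sweep out a locus of codimension four in the product of $M$ with the interior of the universal domain. Graphs in families of dimension at most one sweep out dimension at most three. They generically miss this locus, as in [HS].

For this argument we allow perturbations which decay at infinity with all derivatives. When using Lemma 2, we perturb away from $w^{-1}(\partial D)$. This suffices, because that hypersurface contains no nonconstant sphere and misses the boundary conditions.

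Thus the zero- and one-dimensional moduli spaces have their usual compactifications below each energy bound, and all counts converge in $\Lambda$.

### 3.3 Operations

We obtain groups $HF^*(K,K';k)$ and $HF^*(k)$. Operations from a fixed surface depend on cohomology only on the weights, and compose under gluing. The following standard consequences will be used.

**(F1)** Products add weights. Discs with one output give central elements $c\in HF^0(K,K;k)$, and multiplication by them is continuation. Write $HW^*$ and $SH^*$ for the direct limits. There are unital ring maps $\mathcal{CO}_K:SH^0\to HW^0(K,K)$. They satisfy $\mathcal{CO}_{K'}(e)\,v=v\,\mathcal{CO}_K(e)$ for $v\in HW^*(K,K')$.

**(F2)** Let $K$ be compact. Then $\beta$ is unconstrained along a boundary labelled $K$, because $f$ can cancel it on $K$. Hence continuation maps involving $K$ are invertible. The pairing
$$HW^*(K',K)\otimes HW^{n-*}(K,K')\to HW^n(K,K)\to\Lambda$$
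is perfect, with inverse given by the strip with two outputs. For a rank one local system, the PSS map is a ring isomorphism $H^*(K;\Lambda)\cong HW^*(K,K)$.

We define $\mathcal W$ by Abouzaid–Seidel localization. Let $\mathcal O$ have objects $(K,i)\in\mathcal L\times\mathbb Z$, with
$$\mathcal O((K,i),(K',j))=CF^*(K,K';i-j)\qquad(i>j).$$
If $i=j$ and the branes differ only in their local systems, the morphisms are flat bundle maps, acting strictly. All other morphism spaces vanish. The data are chosen independently of local systems.

Let $\mathcal W(M)$ be the localization of $\mathcal O$ at the elements $c$. By (F1), these act invertibly on $\varinjlim_iH^*\mathcal O((K,i),-)$. The localization lemma [GPS, §3.1 and the proof of Lemma 3.37] then gives
$$H^*\mathcal W((K,i),(K',j))=HW^*(K,K').$$

We need the Cardy relation only before localization. Fix $N>r$, and let $\mathcal O_r\subset\mathcal O$ consist of the $(L,i)$ with $|i|\le r$. Define an $\mathcal O_r$-bimodule and two objects by
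$$\mathcal B(i,j)=CF^*(L,L;2N+i-j),\qquad K^\pm=(K,\pm N).$$

**(F3)** There are a map $\mathcal{OC}:HH_n(\mathcal O_r,\mathcal B)\to HF^0(2N)$ and a degree $n$ bimodule map $\Delta_K:\mathcal B\to\mathcal O(-,K^-)\otimes\mathcal O(K^+,-)$ such that
$$\mathcal{CO}_K\circ\mathcal{OC}=\pm\,\mathsf m_K\circ HH(\Delta_K). \tag{3}$$
Here $\mathsf m_K:H^*\big(\mathcal O(-,K^-)\otimes_{\mathcal O_r}\mathcal O(K^+,-)\big)\to HF^*(K,K;2N)$ is composition.

To obtain (3), use the discs and annuli of [Ab, Proposition 1.3], with the distinguished input labelled by $\mathcal B$. The outputs of the coproduct have weights $N+i$ and $N-j$, whose sum is $2N+i-j$. The closed neck has weight $2N$. So the weights balance on every component of every degeneration.

We may therefore take $\beta$ closed and zero along the boundary throughout. The Liouville rescaling of [Ab], which identifies complexes of different weights, is not needed. Section 3.2 replaces the uses of exactness and the maximum principle. The boundary strata and signs are unchanged.

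Orbits, and chords from $L$ to itself, have a *winding number* $\int dq\in\mathbb Z$. Products, $\mathcal{OC}$ and $\mathcal{CO}_L$ respect this grading.

## 4. The wrapped Floer ring of the section

### 4.1 Generators

Let $\rho(p)$ be compactly supported and equal to $p^2/2$ for $|p|\le2$. Let $\chi(w)$ vanish for $|w|\le1/10$ and equal $1$ outside $\square$. Choose a strictly increasing sequence $(\epsilon_i)_{i\in\mathbb Z}$ of uniformly tiny numbers, and put
$$H_i=iH+\epsilon_i\rho\chi,\qquad L_i=\Psi_{H_i}(L).$$
These Hamiltonians Poisson commute. The Lagrangian $L_i$ lies over the graph of $q_i=i\kappa'+\epsilon_i\rho'$, which avoids $\square$. For $i>j$, the function $q_i-q_j$ has positive derivative, vanishes at $0$, and has limits $\pm(i-j)a$.

For pairs $(L,L)$, $(L,T_\nu)$ and $(T_\nu,L)$ at levels $i>j$, we use the Hamiltonian $H_i-H_j$. It separates by Lemma 1.

For products we take $\mathsf K=-dF$, where $F$ maps $\Sigma$ to the span of the $H_i$ and equals $H_i$ on the boundary of level $i$. The substitution $u\mapsto\Psi_F(u)$ turns solutions into holomorphic triangles on the $L_i$ and $T_\nu$. It changes areas by constants attached to the generators.

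In this picture we use *fibred* almost complex structures, meaning those for which $w$ is holomorphic over $B\setminus\operatorname{int}D$. This is allowed because $\Psi_F$ preserves $\mathcal J_\partial$. The structures are unconstrained over $\operatorname{int}D$, which gives transversality for curves entering that region.

Put $k=i-j$ and $l_+=\max(l,0)$. A circle $p=\mathrm{const}$ winds round $w=0$ exactly when $p>0$. So by (2), the points of $L_i\cap L_j$ are the solutions of
$$(q_i-q_j)(p)=l,\qquad(k-l_+)\nabla\varphi(\mu)=m+kb,\qquad(m,l)\in\mathbb Z^d\times\mathbb Z.$$
There is one generator $\vartheta_{m,l}$ for each pair with
$$|l|<ka,\qquad m+kb\in(k-l_+)\operatorname{int}P. \tag{4}$$

Near it, in product coordinates, $L_i$ and $L_j$ are graphs of differentials of functions of $(\mu,p)$ whose difference has a nondegenerate minimum. Every generator therefore has degree zero.

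The Lagrangian $L_i$ meets $T_\nu$ in one point. We grade $T_\nu$ so that $HF^*(L_i,T_\nu)$ lies in degree zero.

Fix the two inputs of a product on $(L_i,L_j,L_{j'})$ or $(L_i,L_j,T_\nu)$. They determine lifts of the three base curves to the universal cover $\mathbb R^2$ of $B$. These lifts bound a triangle $\tau$, possibly a point. By the degree formula and the open mapping theorem, every contributing holomorphic triangle lies over $\tau$.

**Lemma 4.** *If $\tau$ contains no lift of $D$, then exactly one homotopy class contributes, with count $\pm1$.*

*Proof.* The projection to $\tau$ is the Riemann map, or is constant if $\tau$ is a point. It is unique and regular. In the coordinates (1), the linearized operator is block triangular. It remains to count triangles in the fibre, which we lift to $T^*\mathbb R^d$.

In the first case, the boundary conditions are graphs of $df_1,df_2,df_3$. The differences $f_1-f_2$ and $f_2-f_3$ have the form $(k-l_+)\varphi-\langle m+kb,\cdot\rangle$. By (4) they are proper, with positive definite bounded Hessian.

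Translate $f_3$ to zero and deform both differences linearly to $|\mu|^2/2$. Throughout, each pair of graphs meets transversally in one point and is uniformly separated at infinity. Lemma 3 applies, and exactness excludes bubbles and nonconstant strips. So the count is unchanged. For three linear Lagrangians and the standard complex structure, only the constant triangle remains. It is regular, because its index and kernel are zero.

In the second case, the third boundary condition is the cotangent fibre at $\nu$. Deform $f_1-f_2$ to $|\mu-\nu|^2/2$ instead. ∎

The same projection argument shows that these pairs bound no nonconstant strips.

If $ll'\ge0$, the part of $\tau$ over $|p|\le1$ is empty or lies between nearly horizontal curves close to one integer level. It misses the lifts of $\square$. Hence
$$\vartheta_{m,l}\,\vartheta_{m',l'}\in\Lambda^\times\vartheta_{m+m',l+l'}\qquad(ll'\ge0). \tag{5}$$

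Let $\Pi_k=\mathbb Z^d\cap k(\operatorname{int}P-b)$. For $m\in\Pi_k$, the function $H^m=kH-\langle m,\mu\rangle$ is proper and bounded below. It has the same time-one map as $kH$. So §3 applies with $H^m$ in place of $H$, and the chords of $H_i-H_j-\langle m,\mu\rangle$ correspond to those of $H_i-H_j$.

**Lemma 5.** *The weight one unit of $L$ for $H^m$ is a nonzero multiple of the chord corresponding to $\vartheta_{m,0}$.*

*Proof.* The output of a disc has winding number zero. So it corresponds to some $\vartheta_{m',0}$, and is a loop of class $m'-m$ in a fibre of $w$. The disc has degree zero over $D$, so it avoids $w^{-1}(D)$ by Lemma 2. Hence $m'=m$. The unit is nonzero, because by (F2) it acts invertibly on $HF^*(L,T_\nu)\ne0$. ∎

Taking $m=0$ gives $c\in\Lambda^\times\vartheta_{0,0}$. By (5), continuation maps are injective and preserve labels. Thus $R:=HW^*(L,L)$ lies in degree zero, with basis $\vartheta_{m,l}$ for all $(m,l)\in\mathbb Z^d\times\mathbb Z$. Put $x=\vartheta_{0,-1}$ and $y=\vartheta_{0,1}$.

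### 4.2 Evaluation on tori

Following [Gr], we identify $R$ by evaluating it on torus fibres. Let $T=(T_\nu,\xi)$, with $\xi$ a rank one local system. The action on the line $HW(L,T)$ defines a character $\mathrm{ev}_T:R\to\Lambda$.

Lemma 4 applies to $\vartheta_{m,l}$ for $l\ge0$. For $l=0$ the fibre triangle has area $f(\nu)-\min f$, where $f=kh-\langle m,\cdot\rangle$. Its boundary moves by $k\nabla h(\nu)-m$ along the torus. Divide by the contribution of $c$. We find a multiple $u^m$ of $\vartheta_{m,0}$ such that, for all $T$,
$$\mathrm{ev}_T(u^m)=t^{-\langle m,\nu\rangle}\xi(-m)=:u(T)^m,\qquad\mathrm{ev}_T(y)=C_\nu\,\xi(\delta). \tag{6}$$
Here $C_\nu\ne0$, and $\delta$ generates $H_1(T_\nu)/H_1(\mathbb T)$. The same formulas hold for local systems of higher rank.

By (5) and (6), $u^mu^{m'}=u^{m+m'}$. So the winding-zero part of $R$ is $A$. Every point of $(\Lambda^\times)^d$ is $u(T)$ for some $T$.

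To evaluate $x$, work in the pullback of $M$ to $\mathbb R^2$. Let $\Gamma$ be a simple closed curve which avoids the lifts of $D$ and encloses exactly one of them. Let $T_\Gamma$ be the torus $\{\mu=\nu\}$ over $\Gamma$. Give it the standard spin structure and a local system agreeing with $\xi$ on $H_1(\mathbb T)$. Call a function of the local system a *monomial* if it is a nonzero constant times a holonomy.

**Lemma 6.** *Let $K$ be a lift of $L_i$ or $U$ whose base curve crosses $\Gamma$ transversally twice, cutting the enclosed disc into two bigons. The count of strips over the bigon without $D$ is a monomial. The count over the other bigon is a monomial times $g(u(T))$.*

*Proof.* The first claim follows as in Lemma 4. The base strip is unique, and the fibre strip is constant.

For fibred $J$, a nonconstant disc on $T_\Gamma$ has positive degree over the interior of $\Gamma$. Its Maslov index is twice that degree. Discs of index two are therefore simple [Laz] and cannot break into several discs. They are regular for generic fibred $J$, and sphere bubbling has codimension two. Their counts through a point are invariant under deformation of $J$ and $\Gamma$.

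Deform $\Gamma$ to the circle $s=3$. Then $T_\Gamma$ is a toric fibre. By the maximum principle, its stable $J_M$-discs are exactly its stable discs in $X$. There is no disc breaking along a path of fibred structures ending at $J_M$. So cobordism invariance of the virtual count [FOOO] identifies our counts with the numbers $n_\beta$.

By the open mirror theorem, the disc potential is a monomial times
$$\sum_\alpha z_\alpha\,t^{-\langle\alpha,\nu\rangle}\xi(-\alpha)=g(u(T)).$$
Finally, $CF(K,T_\Gamma)$ has two generators, and the two components of its differential are the two bigon counts. Since $K$ bounds no discs, the square of the differential is $\pm$ the disc potential of $T_\Gamma$ [Oh, FOOO]. This proves the second claim. ∎

**Proposition 7.** *After multiplying $x$ by a unit of $A$, we have $R=A[x,y]/(xy-g)$. This ring is smooth over $\Lambda$.*

*Proof.* The action of $x$ on $HW(L,T)$ counts triangles over
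$$\tau=\{p\le2,\ q_j(p)\le q\le q_i(p)+1\}.$$
This triangle contains one lift of $D$. Call the count $Z$.

Choose $\Gamma$ which contains the side $p=2$ of $\tau$ and otherwise runs just outside $\tau$. The two sloping curves cut the interior of $\Gamma$ into four regions: $\tau$, the opposite triangle $\tau'$, and two side regions. The lifted $T$ agrees with $T_\Gamma$ over $\tau$. So $Z$ also counts the triangles over $\tau$ with boundary on $T_\Gamma$. The count $Z'$ over $\tau'$ is a monomial, by the proof of Lemma 4.

Multiplication by $x$ intertwines the differentials of $CF(L_j,T_\Gamma)$ and $CF(L_i,T_\Gamma)$, formed with these lifts. Disc bubbles do not affect this relation, since they would leave a triangle of negative index. For one of the side regions $\varsigma$, the relation reads
$$Z\cdot\#(\tau'\cup\varsigma)=\pm\,\#(\tau\cup\varsigma)\cdot Z',$$
where $\#$ is the count of strips over a bigon. By Lemma 6, $\mathrm{ev}_T(x)$ is a monomial times $g(u(T))$.

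Fix $\nu=0$. A Laurent polynomial is determined by its values at points of valuation zero. Both $xy$ and $yx$ lie in $A$, and they have the same values. They are therefore equal, and equal to $g$ times a unit.

By (5), $u^mx$ is proportional to $xu^m$. Evaluating at a generic $T$ shows that the two are equal. The same holds for $y$. Also by (5), $R$ is free over $A$ on $1,x^l,y^l$ for $l\ge1$. The presentation follows.

A singular point would give $u\in(\Lambda^\times)^d$ with $\sum z_\alpha u^\alpha(\alpha,1)=0$. The terms of least valuation are indexed by a simplex of the triangulation. Their vectors $(\alpha,1)$ are linearly independent, so this is impossible. ∎

The algebra $\mathcal W(L,L)$ has cohomology in degree zero, so it is quasi-isomorphic to $R$. Hence $L$ split-generates a copy of $\operatorname{Perf}R=D^b\mathrm{Coh}(\operatorname{Spec}R)$.

## 5. Symplectic cohomology in degree zero

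**Proposition 8.** *The map $\mathcal{CO}_L$ is a ring isomorphism from the winding-zero part of $SH^0$ onto $A$.*

*Proof.* Fix $k\geq1$ and restrict to winding number zero. The group $HF^0(L,L;k)$ has basis $\vartheta_{m,0}$, $m\in\Pi_k$. We show that $HF^0(k)$ surjects onto it and has dimension at most $|\Pi_k|$.

*Surjectivity.* We use Seidel's construction [Se2]. On the surface defining $\mathcal{CO}_L$, write $\beta=k\,d\zeta$, where $\zeta:\Sigma\to\mathbb R/\mathbb Z$ vanishes on the boundary. Acting pointwise by $-\zeta m\in\mathbb T$ transforms the equation for $kH$ into the equation for $H^m$.

This transformation is the identity on the boundary and preserves the complex volume form. It therefore identifies gradings and orientation lines. It changes areas by constants attached to the asymptotics. So it identifies the two closed–open maps.

The closed–open map for $H^m$ is unital. By Lemma 5, $\vartheta_{m,0}$ is in the image.

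*The dimension bound.* Let $\tilde\kappa$ be the sum of $k\kappa$ and a small multiple of $(p-\frac12)^2$, cut off outside $|p|\le2$. Its only critical point is a nondegenerate minimum at $p=\frac12$. The Hamiltonian $G=kh(\mu)+\tilde\kappa(p)$ still separates the diagonal.

Since $p+iq$ is $J_M$-holomorphic, the flow satisfies $\dot p=0$ and $\dot q=\tilde\kappa'(p)|\nabla p|^2$. So an orbit of winding number zero lies in $\{p=\frac12\}$ or in $\operatorname{Crit}w$.

On $\{p=\frac12\}$ the orbits form one $n$-torus for each solution of $k\nabla h(\mu)=m\in\Pi_k$. There $G$ has positive definite Hessian in action coordinates. After Morse–Bott perturbation by a perfect Morse function, each torus contributes exactly one generator of degree zero.

The set $\operatorname{Crit}w$ is the union of the toric strata $\{\ell_\alpha=0:\alpha\in I\}$ with $|I|\ge2$. Near such a stratum use a chart $\mathbb C^I\times T^*T^{n-|I|}$ whose remaining actions are integral linear functions of $\mu$. Our grading is the standard one in this chart.

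The flow of $kh$ rotates the factors of $\mathbb C^I$ with speeds $r_\alpha=\partial(kh)/\partial\ell_\alpha$. Since $\sum_I\partial/\partial\ell_\alpha=\partial/\partial\eta$,
$$\sum_{\alpha\in I}r_\alpha=0 .$$
Periodicity on the stratum imposes as many integrality conditions on $\nabla(kh)$ as the dimension of the face. Each condition $r_\alpha\in\mathbb Z$ is one further independent equation. Add to $kh$ a small generic linear function of $\mu$, cut off outside a large ball. Then no $r_\alpha$ is an integer at any periodic torus. Strict convexity and the count over $p=\frac12$ are unchanged.

These finitely many tori are now Morse–Bott. The term $\tilde\kappa(p)$ is small there and has zero differential along $\operatorname{Crit}w$. It changes neither the tori nor their indices.

The directions along the stratum contribute nonnegative degrees, by convexity. A rotation of speed $r$ contributes $-2\lfloor r\rfloor$. So every resulting generator has degree at least
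$$-2\sum_I\lfloor r_\alpha\rfloor=2\sum_I(r_\alpha-\lfloor r_\alpha\rfloor)>0 .$$
There are thus exactly $|\Pi_k|$ generators of degree zero. Hence $\mathcal{CO}_L$ is bijective for each $k$, and we pass to the limit. ∎

## 6. Generation

Write $\mathbf Y=\mathcal W(L,-):D^\pi\mathcal W(M)\to D(R)$. For $T=(T_\nu,\xi)$ of rank one, $\mathbf Y(T)$ is the residue field $\Lambda_{\mathfrak p}$ at $\mathfrak p=\ker\mathrm{ev}_T$.

**Lemma 9.** *The brane $T$ is split-generated by $L$.*

*Proof.* For $v\in H^1(T_\nu;\mathbb Z)$, let $T'$ carry the rank two local system $\xi(1+\varepsilon v)$, where $\varepsilon^2=0$. The sequence $T\to T'\to T$ induces short exact sequences of Floer complexes. It is therefore an exact triangle in $D^\pi\mathcal W(M)$.

The functions $u_1,\dots,u_d,y$ are coordinates near $\mathfrak p$. So by (6), the extensions $\mathbf Y(T')$ span $\operatorname{Ext}^1_R(\Lambda_{\mathfrak p},\Lambda_{\mathfrak p})$. The Ext algebra is an exterior algebra on this space. Thus
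$$\mathbf Y:HW^*(T,T)\to\operatorname{Ext}^*_R(\Lambda_{\mathfrak p},\Lambda_{\mathfrak p}) \tag{7}$$
is surjective. Both sides have dimension $2^n$, so it is an isomorphism.

Let $T_0$ be the object split-generated by $L$ which corresponds to $\Lambda_{\mathfrak p}$. Let $\iota:T_0\to T$ be the evaluation morphism, and $T_1$ its cone. By (7), $\operatorname{Hom}^*(T_1,T)=0$.

The spaces $\operatorname{Hom}^*(T,L)$ and $\operatorname{Hom}^*(T_0,L)=\operatorname{Ext}^*_R(\Lambda_{\mathfrak p},R)$ are both one-dimensional. Let $v'$ generate the first, and let $v''$ generate $\operatorname{Hom}(L,T)$. By (F2), $v''v'\ne0$. By (7), $v''v'\iota\ne0$, so $v'\iota\ne0$.

Hence $\operatorname{Hom}^*(T_1,L)=0$, and so $\operatorname{Hom}^*(T_1,T_0)=0$. Therefore $\operatorname{Hom}^*(T_1,T_1)=0$, and $\iota$ is an isomorphism. ∎

Use the data of §4.1 for $\mathcal B$. Then $\mathcal O_r$ is an ordinary linear category and $\mathcal B$ is an ordinary bimodule. All their spaces are subspaces of $R$.

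**Lemma 10.** *Every class in $HH_*(R)$ comes from $HH_*(\mathcal O_r,\mathcal B)$ for some $r$ and $N$.*

*Proof.* Let $\mathcal O_\infty=\bigcup\mathcal O_r$, and regard $R$ as the bimodule with value $R$ at each pair of objects. As a one-sided module, $R=\varinjlim_{j\to-\infty}\mathcal O_\infty(-,(L,j))$. It is therefore flat, and $R\otimes_{\mathcal O_\infty}R=R$. Hence
$$HH_*(\mathcal O_\infty,R)=HH_*(R,R\otimes^{\mathbb L}_{\mathcal O_\infty}R)=HH_*(R).$$
A cycle involves finitely many objects and finitely many elements of $R$. ∎

**Proof of Theorem A.** Consider the nowhere vanishing form
$$\Omega=\frac{dy}y\wedge\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_d}{u_d}\in\Omega^n_R=HH_n(R).$$
It has winding number zero. Lift it to a class $\tilde\Omega$ of winding number zero by Lemma 10. Let $e\in SH^0$ be the image of $\mathcal{OC}(\tilde\Omega)$.

*Step 1: $\mathcal{CO}_T(e)\ne0$ for every $T=(T_\nu,\xi)$ of rank one.*

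The $\mathcal O_r$-modules $\mathcal O(-,T^-)$ and $\mathcal O(T^+,-)$ have rank one, in degrees $0$ and $n$. For degree reasons, $\Delta_T$ has no higher components.

Its defining disc is obtained by gluing a product triangle to the strip with two outputs. By (F2), that strip gives a nonzero element of the line $HW^0(L,T)\otimes HW^n(T,L)$. So $\Delta_T$ is a nonzero constant times the restriction of $\mathrm{ev}_T:R\to\Lambda_{\mathfrak p}$.

Now apply the functor $\mathcal O\to\mathcal W$ to (3). The class $HH(\Delta_T)(\tilde\Omega)$ maps to a nonzero multiple of the value $\Omega(\mathfrak p)$ in
$$H^0\big(\mathcal W(L,T)\otimes^{\mathbb L}_R\mathcal W(T,L)\big)\cong HH_n(R,\Lambda_{\mathfrak p})=\Omega^n_R\otimes_R\Lambda_{\mathfrak p}.$$
This value is nonzero. By Lemma 9, composition maps this space isomorphically onto $HW^0(T,T)$. This proves Step 1.

*Step 2: $e$ is invertible.*

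Put $f=\mathcal{CO}_L(e)\in A$. By (F1), $\mathcal{CO}_T(e)=f(u(T))\cdot1_T$. So $f$ has no zero on $(\Lambda^\times)^d$. Since $\Lambda$ is algebraically closed, $f$ is a unit of $A$. By Proposition 8, $e$ is a unit.

*Step 3: generation.*

For any brane $K$, the element $\mathcal{CO}_K(e)$ is invertible. By (3), it lies in the image of
$$H^0\big(\mathcal W(L,K)\otimes^{\mathbb L}_R\mathcal W(K,L)\big)\to HW^0(K,K).$$
This image is an ideal, so it contains the identity. By [Ab, Lemma 1.4], $K$ is a summand of a twisted complex on $L$. Proposition 7 completes the proof. ∎

**Proof of Corollary C.** We argue as in [ASm]. The perfect complex $E=\mathbf Y(K)$ has Ext algebra $H^*(K;\Lambda)$. Since $\operatorname{End}E=\Lambda$, it is supported at one point.

Its top cohomology module therefore has a nonzero map to its bottom one. If their degrees differed, this would give a nonzero negative Ext class. So $E$ is a shifted module of finite length. The ring $R$ acts on it through $\operatorname{End}E=\Lambda$, and it is indecomposable. It is therefore the residue field.

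The Ext algebra of a residue field is an exterior algebra on $n$ generators of degree one. The same then holds for $H^*(K;\mathbb Q)$. ∎

## 7. Hypersurfaces

Call a brane *sectorial* if it lies over $\{p\ge-1,\ 0<q<1\}$. This region is the complement in $\mathbb C$ of the ray $[1,\infty)$ and a small disc about $1$.

Lift sectorial branes to the strip $0<q<1$ in the universal cover, and lift $L$ to $q=0$. A chord from $K$ to $K'$ has winding number $l$ if its lift runs from $\tilde K$ to $\tilde K'+l$. This grades the subcategory of $\mathcal W(M)$ on these objects, extending the grading of $R$.

For sectorial branes, $l$ counts crossings of the ray $[1,\infty)$. Following Sylvan's definition of stops [Sy], let $\mathcal W(X,w)$ consist of the sectorial branes and the morphisms of winding number zero.

Theorem A identifies $HW^*(K,K')$ with $\operatorname{Ext}^*_R(\mathbf YK,\mathbf YK')$, compatibly with winding numbers. So $\mathbf Y$ embeds $D^\pi\mathcal W(X,w)$ fully faithfully in the category of perfect *graded* $R$-complexes. Here $x$ has winding number $-1$, and $y$ has winding number $1$.

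Let $K$ be sectorial and put $E=\mathbf Y(K)$. For $p\ge-1$, the flow of $H$ does not decrease $q$. So chords from $L$ to $K$ have $l\ge0$, and chords from $K$ to $L$ have $l\ge1$. This persists under small perturbations. With $E^\vee=R\mathrm{Hom}_R(E,R)$, we obtain
$$E_l\simeq0\ \text{ for }l<0,\qquad(E^\vee)_l\simeq0\ \text{ for }l<1. \tag{8}$$
Put $S=A/(g)$. It is regular by the proof of Proposition 7, and $R/x=S[y]$.

**Lemma 11.** *The functor $V\mapsto V\otimes_SS[y]$ from $\operatorname{Perf}S$ to graded $R$-complexes is fully faithful. Its image contains every perfect $E$ satisfying (8).*

*Proof.* The complex $R\mathrm{Hom}_{\mathrm{gr}}(R/x,E)$ is the fibre of $x:E_0\to E_{-1}$. For $E=R/x$ this is $S$, which proves full faithfulness.

If $E$ satisfies (8), this complex $V$ of $S$-modules is quasi-isomorphic to $E_0$. It has bounded, finitely generated cohomology, so it is perfect. The counit $V\otimes_SS[y]\to E$ is a quasi-isomorphism in winding numbers $\le0$. It remains to show that $y:E_{l-1}\to E_l$ is a quasi-isomorphism for $l>0$.

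Let $E'$ be the cone of $y$, so that $E'_l=\operatorname{Cone}(E_{l-1}\to E_l)$. Its cohomology is killed by $y^2$. It is also killed by a power of $x$, since it is finitely generated with winding numbers bounded below. So it is finite over $A$.

The map $\operatorname{Spec}R\to\operatorname{Spec}A$ is Gorenstein of relative dimension one. Its dualizing module is free on $dy/y$, which has winding number zero. Grothendieck duality gives a graded isomorphism
$$(E')^\vee\simeq R\mathrm{Hom}_A(E',A)[-1].$$
On the other hand, $((E')^\vee)_l$ is the fibre of $(E^\vee)_l\to(E^\vee)_{l+1}$. By (8), this vanishes for $l<0$. Hence $E'_l\simeq0$ for $l>0$. ∎

**Proof of Theorem B.** By Lemma 11, $D^\pi\mathcal W(X,w)$ is a thick subcategory of $\operatorname{Perf}S$. Write $\mathbf Y(U)=V\otimes_SS[y]$.

Compute $HW^*(U,T)$ in weight zero, as (F2) allows. There are two generators. The differential counts strips over the bigon containing $D$ which is bounded by the base curve of $U$ and the line $p=2$.

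Choose $\Gamma$ which contains the vertical side of this bigon and otherwise runs just outside it. By Lemma 6, the differential is a monomial times $g(u(T))$.

So $\operatorname{Ext}^*_R(\mathbf YU,\mathbf YT)\ne0$ whenever $g(u(T))=0$. Every closed point of $\operatorname{Spec}S$ arises in this way, so $V$ has full support. By the Hopkins–Neeman theorem [Ne], a perfect complex with full support over a noetherian ring split-generates all perfect complexes. Thus $U$ split-generates, and $D^\pi\mathcal W(X,w)\simeq\operatorname{Perf}S=D^b\mathrm{Coh}(\operatorname{Spec}S)$. ∎
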